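# Polytope Volume in $m^{7/3+o(1)}$ Time via Restricted Gaussians

Claude

*Autonomous unpublished manuscript*

## Abstract

We approximate the volume of any polytope with $m$ facets to constant relative error in $m^{7/3+o(1)}$ arithmetic operations, up to polylogarithmic factors in the aspect ratio. No rounding or warm start is assumed. The algorithm is built from restricted Gaussians, that is, Gaussians conditioned to lie in the polytope, and has two main parts.

- The log-volume of a nearly isotropic polytope is, up to a polynomially small error, a fixed linear combination of **constantly many** Gaussian log-volumes. This replaces the cooling schedule of earlier algorithms.
- After its walls are slightly softened, each Gaussian log-volume is given by the expected value of a random convex program. We estimate this value by multilevel Monte Carlo, solving all instances together by fast matrix multiplication. A short billiard annealing removes the softening.

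## 1 Introduction

Volume computation is the problem for which Dyer, Frieze and Kannan [DFK91] introduced logconcave sampling, and it remains the field's benchmark. For a body in $\mathbb R^d$ given by a membership oracle, $\tilde O(d^3)$ queries suffice [CV18, LPST26].

Lee, Shen and Tian [LST21] asked which kinds of structure make logconcave distributions easier to handle, and how much of convex optimization can be brought to bear on them. Their central object is the *restricted Gaussian*, with density proportional to $\exp(-|x-y|^2/2\eta-g(x))$.

We study their question for explicit polytopes, where the gap with optimization is wide. Linear programs with $m$ constraints are solved in roughly matrix multiplication time [CLS19]. Volume algorithms average about $d$ samples, and a sample costs at least one pass over the $m\times d$ input unless work is shared. For $m=O(d)$ this is cubic. We make two contributions.

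1. We reduce volume to a constant number of normalizing constants of restricted Gaussians (Theorem 2).
2. We compute such a normalizing constant from only about $m^{1/3}$ accurate samples, together with many coarse solutions of a convex program (Theorem 3).

### 1.1 Our results

Let $\omega(1,1,\alpha)$ be the exponent of multiplying an $n\times n$ matrix by an $n\times n^\alpha$ matrix, and set
$$\tau:=\max\{\omega(1,1,1),\ \omega(1,1,\tfrac13)+\tfrac13\}.$$
The bounds $\omega(1,1,1)<2.258$ and $\omega(1,1,0.465)=2$ of [Ope26] give $\tau=7/3$. The older bounds of [VXXZ24] already give $\tau<2.372$.

**Theorem 1.** *There is a universal $C$ such that the following holds for every fixed $a>0$. Given $K=\{x\in\mathbb R^d:Ax\le b\}$ with $m$ constraints, concentric balls inside and around $K$ with ratio of radii $\varrho$, and $\epsilon\in(0,1)$, a randomized algorithm returns $(1\pm\epsilon)\operatorname{vol}(K)$ with probability at least $3/4$. It uses $O(m^{\tau+a}\epsilon^{-C}\log^C(2\varrho))$ arithmetic operations.*

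**Extrapolation framework.** Let $\gamma$ be the standard Gaussian measure, and $\gamma|_P$ its conditioning on $P$.

**Definition 1.** A polytope $P$ inside the ball of radius $m^2$ about $0$ is *$r$-centered* if the mean $\bar x$ of $\gamma|_P$ has $|\bar x|\le\sqrt m/r$ and is at distance at least $r$ from every constraint hyperplane.

**Theorem 2.** *Fix $a>0$ and an integer $p\ge3$. Suppose the uniform measure on $K$ has covariance between $I/20$ and $I$. Draw $x$ uniformly from $K$ and $Z\sim\gamma$, and set*
$$K_s:=s(K-x)-Z,\qquad \Gamma(s):=\log\gamma(K_s)+\tfrac d2\log\tfrac{2\pi}{s^2}+\tfrac12|Z|^2 .$$
*For $0<s\le m^{-a}$,*
$$\mathbb E\Big|\log\operatorname{vol}(K)-\sum_{j=1}^p(-1)^{j+1}\binom pj\Gamma(js)\Big|\le d\,s^p\log^{O(p)}m .$$
*With probability $1-o(1)$, each of these $K_{js}$ is $(s/10)$-centered.*

**Gaussian volumes.** The base algorithm handles the polytopes that Theorem 2 produces.

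**Theorem 3.** *Fix $a>0$, let $\epsilon\in[1/m,1)$, and put $\Xi=m^a/\epsilon$. Given a $\frac1{10\Xi}$-centered polytope $P$ and one sample from $\gamma|_P$, Algorithm 2 returns $\log\gamma(P)\pm o(\epsilon)$ with probability $1-o(1)$, in $m^\tau\Xi^{O(1)}$ operations.*

Theorem 1 has three limitations. Its dependence on $\epsilon$ is a larger power than the usual $\epsilon^{-2}$. It gives no gain when $m$ is much larger than $d$. Its exponent $7/3$ is below the matrix multiplication bounds known before 2026, but above the current ones.

### 1.2 Previous work

**Volume and polytope sampling.** Table 1 lists earlier bounds for constant $\epsilon$. All of them are at least cubic.

| Method | Task | Cost, up to logarithms |
|---|---|---|
| Simulated annealing [LV06a] | volume | $d^4$ queries |
| Gaussian cooling and rounding [CV18, LPST26] | volume | $d^3$ queries |
| Amortized ball walk [MV19] | volume | $md^{4.5}$ operations |
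| Batched ball walk [JLLV26] | volume | $md^{3.69}$ operations |
| Riemannian HMC [LV18] | volume | $m^2d^{\omega-1/3}$ operations |
| Barrier proximal sampler [GSTY26] | one sample | $m^2d^{\omega-1}$ operations |
| **Theorem 1** | volume | $m^{7/3+o(1)}$ operations |

*Table 1. Here $\omega=\omega(1,1,1)$.*

**Localization and cumulants.** Theorem 2 uses Eldan's stochastic localization [Eld13]. Appell tensors and the evolution of cumulants under localization appear in the recent proofs of the KLS conjecture [BKL26, BK26]. Bounding a tensor network by orienting it follows Mingo and Speicher [MS12].

**Dimensional reduction.** Parisi and Sourlas [PS79] found that the solution of a noisy elliptic equation in two extra dimensions has a Gibbs law at each point. Rigorous versions are in [KLP84, ADG20]. Proposition 2 is a finite-dimensional form of their identity, which we prove directly.

**Algorithmic tools.** We use multilevel Monte Carlo [Gil08], accelerated coordinate descent [FR15], and the robust interior point method of [CLS19, LSZ19], with the update schedule of [LV21]. Exact billiards for truncated Gaussians are from [PP14], and their Gram matrix implementation is used in [CEF19]. Mixing bounds for reflected dynamics appear in [EL26, LPST26].

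### 1.3 Technical overview

**Removing the Gaussian.** The function $\Gamma(s)$ tends to $\log\operatorname{vol}(K)$ as $s\to0$. For a Gaussian with a fixed center, the analogous function can change regime abruptly, so it cannot be extrapolated. Our random center makes $\gamma|_{K_s}$ a Bayesian posterior. Derivatives in $s$ are then described by cumulant networks without cut vertices. Such a network costs at most one factor of $d$ at any fixed order.

**Sharing work between samples.** A Gaussian log-volume is proportional to $\mathbb EF(X)$, where $F$ is the value of a convex program with Gaussian input $X$. Its variance is about $m$. About $k$ passes of dual coordinate descent evaluate a smoothed version of $F$ whose difference from $F$ has variance $m/k^2$. Thus only $m/k^2$ instances need $k$ passes. When all instances use the same coordinate order, a pass reduces to matrix products.

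**The finest scales.** Continuing to $k=\sqrt m$ would cost $m^{5/2}$. We stop at $k=m^{1/3}$, which suffices to solve a version with walls of thickness $m^{-2/3}$. That version is only about $m^{1/3}$ annealing steps from the true one, and each step costs $m^2$.

### 1.4 Roadmap

Section 3 proves Theorem 2, and Section 4 deduces Theorem 1. Section 5 expresses Gaussian integrals as optimal values, and Section 6 proves Theorem 3. Appendix A treats inexact subroutines, and Appendix B gives the rounding procedure.

## 2 Preliminaries

### 2.1 Notation

We work in the real RAM model, with elementary functions, the normal distribution function $\Phi$, and scalar random draws at unit cost. The rows $a_i$ of $A$ are unit vectors. We write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm, and $\|\cdot\|$ for the operator norm.

Throughout, $a\in(0,1)$ is fixed, $m$ is large, and $L=\lceil\log^2m\rceil$. A quantity is *negligible* if it is eventually smaller than every fixed power of $1/m$. We write $u\lesssim v$ for $u\le\Xi^Cv$ with $C$ universal, and $O^*(v)$ for such a quantity.

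### 2.2 Technical facts

We freely use Gaussian concentration, the Gaussian Poincaré inequality, Prékopa's theorem and the Brascamp–Lieb variance inequality.

**Fact 1** [Kla23]. A logconcave measure in dimension at most $2m$ with covariance $\Sigma$ has Poincaré constant $O(\|\Sigma\|\log m)$.

**Fact 2.** A nonnegative logconcave random variable has standard deviation at most its mean. A logconcave density on $\mathbb R^k$ is at least $e^{-k}$ times its maximum at its mean [Fra97].

**Fact 3** [BL96]. If $\nu$ is $1$-strongly logconcave, then $\mathbb E_\nu|f-\mathbb E_\nu f|\le C\,\mathbb E_\nu|\nabla f|$.

**Fact 4** [LEC67]. Let $v$ be a vertex of a connected multigraph with no cut vertex. The vertices can be ordered, starting from $v$, so that all but the first and last have both an earlier and a later neighbor.

**Fact 5.** For $s^{1/3}\le n\le s$, an $s\times s$ by $s\times n$ product costs $s^{\tau-1/2+o(1)}\sqrt n$. This follows from convexity of $\omega(1,1,\cdot)$.

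**Fact 6** [FR15]. Let $\mathcal E(\lambda)=\frac12|A^\top\lambda-X|^2+\sum_{i\le m}g_i(\lambda_i)$, where the $\lambda_i$ are the rows of $\lambda$ and the $g_i$ are convex. Let $\lambda^*$ be a minimizer. After $km$ steps from $\lambda^0$, accelerated proximal coordinate descent returns $\lambda$ with
$$\mathbb E\,\mathcal E(\lambda)-\mathcal E(\lambda^*)\le\frac4{k^2}\Big(\mathcal E(\lambda^0)-\mathcal E(\lambda^*)+\tfrac12|\lambda^0-\lambda^*|^2\Big).$$
The method stores two arrays. A step picks a uniform $i$ and reads row $i$ of the quadratic's gradient at a linear combination of the arrays. It then calls the proximal map of $g_i$ and changes row $i$ of each array.

## 3 Extrapolation framework

Let $\nu$ have log-Laplace transform $\Lambda$. Its cumulants are $\kappa_j=\nabla^j\Lambda(0)$. Its Appell tensors are defined by $e^{\theta\cdot x-\Lambda(\theta)}=\sum_j\langle\mathsf A_j(x),\theta^{\otimes j}\rangle/j!$.

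**Lemma 1.** *Let $\nu$ have Poincaré constant $c$.*

1. *For symmetric $S$, $\|\langle S,\mathsf A_j\rangle\|_{L^2}\le j!\,c^{j/2}|S|$.*
2. *$\big\|f-\sum_{j<p}\langle\mathbb E\nabla^jf,\mathsf A_j\rangle/j!\big\|_{L^2}\le c^{p/2}\|\nabla^pf\|_{L^2}$.*
3. *For $i,j\ge1$, the cumulant $\kappa_{i+j}$, viewed as a map from $i$-tensors to $j$-tensors, has norm at most $C_{i+j}c^{(i+j)/2}$. In particular $|\kappa_j|\le C_jc^{j/2}\sqrt d$ for $j\ge2$.*

*Proof.* The generating function gives $\mathbb E\nabla^i\langle S,\mathsf A_j\rangle=j!\,S\,\mathbf 1_{i=j}$. In the first two claims, all derivatives of the left side below the top order therefore have mean zero. Iterating the Poincaré inequality proves both.

For the third claim, multiply two generating functions and take expectations:
$$\Lambda(\theta+\eta)-\Lambda(\theta)-\Lambda(\eta)=\log\Big(1+\sum_{i,j\ge1}\frac{\langle\mathbb E[\mathsf A_i\otimes\mathsf A_j],\theta^{\otimes i}\otimes\eta^{\otimes j}\rangle}{i!\,j!}\Big).$$
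Expanding the logarithm writes our map as a finite combination of symmetrized tensor products of the maps $\mathbb E[\mathsf A_{i'}\otimes\mathsf A_{j'}]$. The first claim bounds each of these by $i'!j'!c^{(i'+j')/2}$. ∎

Translate $K$ so that its uniform measure $\nu_0$ has mean zero. Let $\nu_t\propto e^{\theta_t\cdot u-t|u|^2/2}\nu_0(du)$, where $\theta_t$ is $tx$ plus an independent Brownian motion. This is the law of $x$ given $\theta_t$. Write $\bar x_t$, $\Sigma_t$ and $\kappa_j(t)$ for its mean, covariance and cumulants.

The localization equation is $d\nu_t=(u-\bar x_t)\cdot dB_t\,\nu_t$ for a Brownian motion $B$ [Eld13]. So the log-Laplace transform of $\nu_t$ satisfies $d\Lambda=(\nabla\Lambda-\bar x_t)\cdot dB_t-\frac12|\nabla\Lambda-\bar x_t|^2dt$. Differentiating at zero gives
$$d\kappa_j=\kappa_{j+1}\cdot dB_t-\frac12\sum_{\emptyset\ne S\subsetneq[j]}\kappa_{|S|+1}\cdot\kappa_{j-|S|+1}\,dt. \tag{1}$$
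The dot contracts one index, and the two factors carry the indices in $S$ and in its complement.

**Lemma 2.** *For $t\le m^{-a}$, the following hold except with negligible probability: $\|\Sigma_t\|\le2$, and $b_i-a_i\cdot\bar x_t\ge1/10$ for all $i$. Every fixed moment of the Poincaré constant of $\nu_t$ is polylogarithmic.*

*Proof.* Stop the process when $\|\Sigma_t\|$ reaches $2$. Before then, the slices $H_l$ of $\kappa_3$ satisfy $\sum_lH_l^2\preceq O(\log^3m)I$, by Lemma 1 and Fact 1. By (1), the drift of $d+\operatorname{tr}\Sigma^L$ is at most
$$L^2\operatorname{tr}\Big(\Sigma^{L-2}\sum_lH_l^2\Big)\le O(L^2\log^3m)(d+\operatorname{tr}\Sigma^L).$$
Its stopped expectation is thus at most $4d$, and the stopping probability is at most $4d\,2^{-L}$. Since $K$ has diameter $O(d)$, the moment bound follows.

Let $\sigma_t=b_i-a_i\cdot\bar x_t$. Fact 2 gives $\sigma_0\ge1/\sqrt{20}$. Before stopping, it also shows that this martingale has volatility $|\Sigma_ta_i|\le\sqrt2\,\sigma_t$. Hence $\sigma_t$ halves with probability at most $e^{-c/t}$. ∎

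**Lemma 3.** *Let $M_j(t)=\mathbb E\kappa_j(t)$. For fixed $j\ge2$ and $i\ge0$, and $t\le m^{-a}$, we have $|M_j^{(i)}(t)|\le\sqrt d\log^{O(i+j)}m$.*

*Proof.* Fix a unit $j$-tensor $T$. A *network* is a connected multigraph with no loop and no cut vertex. One vertex carries $T$. Every other vertex carries the cumulant whose order is its degree, which is at least $2$. The value of the network is the contraction along all edges. For example, $\langle T,\kappa_j\rangle$ is a network with two vertices.

By (1) and Itô's formula, the derivative of the expected value of a network is a bounded combination of expected values of new graphs. These arise in two ways.

- An edge is added between two distinct cumulant vertices.
- A cumulant vertex is split into two adjacent vertices, each keeping at least one old edge.

Neither operation creates a loop or a cut vertex. For the second, deleting one new vertex leaves the other attached to the rest of the old graph, which is connected. Hence $\langle T,M_j^{(i)}\rangle$ is a bounded combination of expected values of networks with $i+j$ edges.

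Order such a network by Fact 4, starting at $T$, and contract in that order. Each intermediate vertex acts as a linear map from its earlier edges to its later edges, and both sets are nonempty. The last vertex contributes its Hilbert–Schmidt norm. By Lemma 1, the value is at most $\sqrt d$ times a power of the Poincaré constant of $\nu_t$, up to a constant. Now apply Lemma 2. ∎

*Proof of Theorem 2.* A change of variables gives
$$\Gamma(s)=\log\operatorname{vol}(K)-sZ\cdot x-\tfrac{s^2}2|x|^2+f_s(x,Z),\qquad f_s:=\log\mathbb E_{u\sim\nu_0}e^{(s^2x+sZ)\cdot u-s^2|u|^2/2}.$$
This also defines $\Gamma(0)=\log\operatorname{vol}(K)$. The error in the theorem is, up to sign, the $p$-th finite difference of $\Gamma$ at $0$ with step $s$. Only $f_s$ contributes to it.

The vector $s^2x+sZ$ has the law of $\theta_{s^2}$. Let $E_s$ be the map $y\mapsto(s^2y,sy)$. The derivatives of $f_s$ in $(x,Z)$ are $\nabla^jf_s=E_s^{\otimes j}\kappa_j(s^2)$. Apply Lemma 1 to the law of $(x,Z)$, which does not depend on $s$:
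$$f_s=\sum_{j<p}\frac1{j!}\langle E_s^{\otimes j}M_j(s^2),\mathsf A_j(x,Z)\rangle+R_s,\qquad\|R_s\|_{L^2}\le\sqrt d\,s^p\log^{O(p)}m .$$
Here $M_0(s^2):=\mathbb Ef_s$ and $M_1=0$. Itô's formula gives $M_0'=\frac12\mathbb E|\bar x_t|^2=\frac12\operatorname{tr}(\Sigma_0-M_2)$.

By Lemma 3, each deterministic coefficient $E_s^{\otimes j}M_j(s^2)$ has $p$-th derivative of norm at most $d\log^{O(p)}m$. Its finite difference is at most $s^p$ times this. The first part of Lemma 1 now gives the error bound.

Finally, $\gamma|_{K_s}$ is a translate of $\nu_{s^2}$ scaled by $s$, so Lemma 2 gives the distance to the walls. It is also the conditional law of $-Z$ given $K_s$. Its mean therefore has expected squared norm at most $d$, and Markov's inequality finishes the proof. ∎

## 4 A faster runtime for volume: proof of Theorem 1

We use the following subroutine, proved in Appendix B.

**Proposition 1.** *In $m^{\tau+o(1)}\operatorname{polylog}(\varrho/\delta)$ operations one can sample uniformly from $K$ to total variation $\delta$. In the same time one can find, with probability $1-\delta$, a linear map after which the covariance of $K$ lies between $I/20$ and $I$.*

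> **Algorithm 1: Volume**
> 1. Round $K$ by Proposition 1. Draw a nearly uniform $x\in K$, and $Z\sim\gamma$.
> 2. Set $s=1/\Xi$ and $p=\lceil2/a\rceil+1$.
> 3. For $j\le p$, estimate $\log\gamma(K_{js})$ by Algorithm 2, giving it the sample $-Z$.
> 4. Form the combination in Theorem 2, exponentiate, and correct for the determinant of the rounding map.

If $\epsilon<1/m$, the algorithm of [LV06a] already runs in time $\epsilon^{-O(1)}\operatorname{polylog}\varrho$. Otherwise run Algorithm 1 with $\delta=1/m$.

Up to probability $O(1/m)$, the rounding succeeds and $x$ is exactly uniform. The extrapolation error is then $o(\epsilon)$ with probability $1-o(1)$. Given $K_{js}$, the point $-Z$ has law $\gamma|_{K_{js}}$, so Theorem 3 applies to each call. There are constantly many calls and the coefficients are constant, so a union bound proves correctness. The cost is $m^\tau\Xi^{O(1)}\operatorname{polylog}\varrho$. Rescaling $a$ gives the theorem. ∎

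## 5 Gaussian integrals as optimal values

Fix an integer $\ell$. Let $\mathbb T=\mathbb R^2/\ell\mathbb Z^2$ and $N=(2\ell^2+1)^2$. Define $\mathbf k:\mathbb T\to\mathbb R^N$ to have the constant coordinate $1/\ell$ and the coordinates
$$\tfrac{\sqrt2}{\ell}e^{-\pi|n|^2/2\ell^2}\big(\cos,\sin\big)(2\pi n\cdot z/\ell),$$
one pair for each pair $\pm n$ of nonzero points of $\{-\ell^2,\dots,\ell^2\}^2$.

Put $q(z)=e^{-\pi|z|^2}$. By Poisson summation, $\mathbf k(z)\cdot\mathbf k(w)$ is the periodization of $q(z-w)$, up to an error $e^{-\ell^2}$ in value and gradient. In particular $|\mathbf k|\le2$.

For convex $V$ and a standard Gaussian matrix $X\in\mathbb R^{d\times N}$, define
$$F_V(X):=\min_{\Theta\in\mathbb R^{d\times N}}\ \tfrac12|\Theta-X|^2+\int_{\mathbb T}V(\Theta\mathbf k(z))\,dz. \tag{2}$$
The minimizer $\Theta$ is $1$-Lipschitz in $X$, and $\nabla F_V=X-\Theta$. Translations of $\mathbb T$ act orthogonally on $\mathbf k$, so the field $\varphi(z)=\Theta\mathbf k(z)$ is stationary. Let $Z_V=\int e^{-V}d\gamma$ and $\nu_V=e^{-V}\gamma/Z_V$.

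**Proposition 2.** *Let $B\ge\max(d,2)$ and $\ell\ge C\log^2B$. Suppose one of the following holds.*

1. *$V$ is $C^2$ and convex, with $|\nabla V(0)|\le B$ and $\nabla^2V\preceq BI$.*
2. *$V$ is the convex indicator of a polytope with at most $B$ facets, which contains a ball of radius $1/B$ and lies within distance $B$ of $0$.*

*Then $W_2(\operatorname{Law}\varphi(0),\nu_V)\le e^{-c\sqrt\ell}$ and $|\mathbb EF_V+\ell^2\log Z_V|\le e^{-c\sqrt\ell}$.*

We first need a decay estimate of Combes–Thomas type. Let $Q$ be convolution with $q$ on the plane.

**Lemma 4.** *Let $H(z)$ be a measurable matrix field on $\mathbb R^2$ with $0\preceq H\preceq BI$. The kernel of $R=(I+QH)^{-1}Q$ satisfies $\|R(z,w)\|\le CB\exp(-\ell^{-1/4}|z-w|)$.*

*Proof.* With $S=H^{1/2}$, we have $R=Q-QS(I+SQS)^{-1}SQ$. For real $|\alpha|\le\ell^{-1/4}$, the operator $Q_\alpha=e^{\alpha\cdot z}Qe^{-\alpha\cdot z}$ has Fourier multiplier $\exp(-\pi|\zeta|^2-i\alpha\cdot\zeta+|\alpha|^2/4\pi)$. Its real part is negative only for $|\zeta|\ge\ell^{1/4}$, so it is at least $-e^{-\sqrt\ell}\ge-1/2B$. Thus $\|(I+SQ_\alpha S)^{-1}\|\le2$.

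An imaginary part in $\alpha$ only conjugates by a unitary. By analytic continuation from imaginary $\alpha$, this inverse equals $e^{\alpha\cdot z}(I+SQS)^{-1}e^{-\alpha\cdot z}$. Pair it with the two outer Gaussian kernels and take $\alpha$ along $z-w$. ∎

*Proof of Proposition 2.* Begin with case 1. In this proof, $\approx$ denotes equality up to $e^{-c\ell^{3/4}}$, which absorbs powers of $B$ and $\ell$. All moments used below are bounded by such powers.

**Setup.** Fix a smooth vector field $u$ with $|u|\le1$ and $\|Du\|\le1$. Set $U=Du(\varphi(0))$ and $H(z)=\nabla^2V(\varphi(z))$, extended periodically. With $R$ as in Lemma 4, put
$$\chi(z)=\mathbb E[u(\varphi(0))\cdot\nabla V(\varphi(z))],\qquad\rho(z)=\mathbb E\operatorname{tr}[U\,R(0,z)H(z)].$$
Let $Q_0$ be the operator on $\mathbb T$ with kernel $\mathbf k(z)\cdot\mathbf k(w)$, and let $\xi=X\mathbf k$. Optimality in (2) reads $\varphi=\xi-Q_0\nabla V(\varphi)$. So the derivative of $\varphi$ with respect to $\xi$ is $(I+Q_0H)^{-1}$.

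Replacing $Q_0$ by the periodization of $Q$ changes the kernels below by $e^{-\ell^2}\operatorname{poly}(B,\ell)$. This follows from the resolvent identity and $\|(I+SQ_0S)^{-1}\|\le1$. After this replacement, the derivative is the periodization of $T=(I+QH)^{-1}=I-RH$.

**First identity.** Gaussian integration by parts and $R=Q-RHQ$ give
$$\mathbb E[u(\varphi(0))\cdot\xi(0)]\approx\mathbb E\operatorname{tr}[UR(0,0)]=\mathbb E\operatorname{div}u(\varphi(0))-\int_{\mathbb R^2}q\rho. \tag{3}$$

**Second identity.** Translation in $z_j$ is the flow $X\mapsto Xe^{tJ}$, where $\partial_j\mathbf k=J\mathbf k$ and $J$ is antisymmetric. For Lipschitz $f,g$,
$$\mathbb E[f\langle\nabla g,XJ\rangle]=\mathbb E\langle(\nabla f)J,\nabla g\rangle,$$
because the term containing $\nabla^2g$ vanishes by antisymmetry. Apply this to the coordinates of $u(\varphi(0))$ and $\nabla V(\varphi(z))$.

The kernel $\mathbf k(w)\cdot J\mathbf k(w')$ approximates the periodization of $2\pi(w_j-w'_j)q(w-w')$. The latter is the kernel of the commutator $2\pi[z_j,Q]$. Since $H$ commutes with multiplication by $z_j$,
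$$T[z_j,Q]T^*=(I-RH)z_jR-Rz_j(I-HR)=[z_j,R].$$
The right side has kernel $-z_jR(0,z)$ at $(0,z)$. For $|z|\le\ell/2$, Lemma 4 lets us discard its other periodic images. Hence
$$\nabla\chi(z)\approx-2\pi z\,\rho(z). \tag{4}$$

**Stein's equation.** Integrating by parts in polar coordinates and using (4),
$$\int q\chi=\chi(0)+\int q(z)\frac{z\cdot\nabla\chi(z)}{2\pi|z|^2}dz\approx\chi(0)-\int q\rho .$$
The optimality condition gives $\mathbb E[u\cdot\varphi(0)]\approx\mathbb E[u\cdot\xi(0)]-\int q\chi$. Substituting (3), the $\rho$ terms cancel:
$$\mathbb E\big[\operatorname{div}u(Y)-u(Y)\cdot(Y+\nabla V(Y))\big]\approx0,\qquad Y=\varphi(0).$$

Call this error $\eta$. Add independent $N(0,\eta I)$ noise to $Y$, and let $f$ be the density of the result with respect to $\nu_V$. Convolving a vector field bounded by $1$ with this noise gives a field with derivative at most $\eta^{-1/2}$. Taking the supremum over such fields yields $\mathbb E_{\nu_V}|\nabla f|\le\sqrt\eta\operatorname{poly}(B)$. Fact 3 bounds the total variation, and fourth moments convert this to $W_2$.

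For the value, integrate over $t\in[0,1]$ the identities
$$\tfrac d{dt}\mathbb EF_{tV}=\ell^2\,\mathbb EV(\varphi_{tV}(0)),\qquad\tfrac d{dt}\log Z_{tV}=-\mathbb E_{\nu_{tV}}V.$$

**Case 2.** Apply case 1 to $V'=\beta\sum_i\psi(a_i\cdot x-b_i)$, where $\psi$ vanishes on $(-\infty,0]$ and $\psi''(y)=\min(y_+,1)$. Take $\beta=e^{c'\sqrt\ell}$ with $c'$ small, and write $M$ for $\operatorname{poly}(B,\ell,|X|)$.

A constant feasible field has cost at most $M$. So the minimizing field for $V'$ is $M$-Lipschitz and has penalty at most $M$. Its largest violation is therefore at most $M\beta^{-1/5}$. Moving it by a fraction $M\beta^{-1/5}$ toward the center of the inner ball makes it feasible.

The two optimal values thus differ by at most $M\beta^{-1/5}$. By strong convexity, the minimizers differ by at most $M\beta^{-1/10}$. Dilating about the same center shows that $\nu_{V'}$ and $\log Z_{V'}$ are within $\operatorname{poly}(B)\beta^{-c}$ of $\nu_V$ and $\log Z_V$. For $C$ large, all these errors are $e^{-c\sqrt\ell}$. ∎

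## 6 Gaussian volumes of centered polytopes

Let $P=\{Ax\le b\}$ be $r$-centered with $r=1/10\Xi$, and put $\delta=r/2$. For $h>0$, soften the walls by setting
$$y_i=\frac{a_i\cdot x-b_i}h,\qquad v(y)=-\log\Phi(-y),\qquad V_h(x)=\sum_iv(y_i).$$
Let $V_0$ be the convex indicator of $P$. In this section we write $Z_h(b)$, $\nu_h$, $F^h(b)$ and $\Theta^h$ for the objects of Section 5 with $V=V_h$ and $\ell=\lceil\log^3m\rceil$. Note that $Z_h(b)=\mathbb EZ_0(b+hw)$ for standard Gaussian $w\in\mathbb R^m$, and that $\log Z_h$ is concave in $b$.

For a large universal $C_0$, set
$$h_-=\Xi^{-C_0}m^{-1},\qquad h_+=\Xi^{-C_0}m^{-2/3},\qquad\theta=\Xi^{-C_0}m^{-1/3}.$$
The exponents hidden in our error bounds do not depend on $C_0$. For $h\in[h_-,h_+]$, write $D=mh+1$. Then $hD^2\le4\Xi^{-C_0}$.

> **Algorithm 2: GaussianVolume**
> 1. Take $h_-=h_0<\dots<h_J=h_+$ geometrically, with ratio at most $1+\theta$ and $J=O(\theta^{-1}\log m)$.
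> 2. From the given sample, generate $x_j\sim\nu_{h_j}$ in turn by billiards (Section 6.2).
> 3. Compute an estimate $\bar F$ of $\mathbb EF^{h_+}$ (Section 6.5).
> 4. Return $-\bar F/\ell^2+\sum_{j<J}(V_{h_{j+1}}-V_{h_j})(x_j)$.

### 6.1 Soft walls

**Lemma 5.** *For $h\in[h_-,h_+]$:*

1. *$Z_0(b-\delta\mathbf 1_S)\ge4^{-|S|}Z_0(b)$ for every $S\subseteq[m]$.*
2. *$|\log Z_h(b)-\log Z_0(b)|\lesssim mh$, and $\nu_h$ is within total variation $O^*(mh)$ of $\nu_0$.*
3. *$\log\mathbb E_{\nu_h}e^{V_h/2}\lesssim D$.*
4. *$\mathbb E_{\nu_h}e^{y_i}=O(1)$ for every $i$.*

*Proof.* Let $f$ be the marginal density of $\nu_0$ on the span of $\{a_i\}_{i\in S}$, which has dimension $k\le|S|$. Let $\bar x$ be its mean. By Fact 2, $f(\frac{x+\bar x}2)\ge e^{-k/2}f(x)$. The midpoints therefore have mass at least $2^{-k}e^{-k/2}\ge4^{-k}$, and their slacks on $S$ are at least $\delta$. This proves the first claim.

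By concavity, a supergradient $g$ of $\log Z_0$ at $b$ has $0\le g_i\lesssim1$. For every $b'$,
$$\Phi(L)^mZ_0(b'-hL\mathbf 1)\le Z_h(b')\le Z_0(b)\exp\big(g\cdot(b'-b)+h^2|g|^2/2\big). \tag{5}$$
Concavity and the first claim give $Z_0(b-hL\mathbf 1)\ge e^{-O^*(mh)}Z_0(b)$. On this smaller polytope $V_h$ is negligible. The second claim follows.

We have $\Phi(-y)^{1/2}\le(1+1/m)\Phi(L-y/2)$. Hence $\mathbb Ee^{V_h/2}\le eZ_{2h}(b+2hL\mathbf 1)/Z_h(b)$, and (5) gives the third claim.

Similarly $e^y\Phi(-y)\le C\Phi(2-y)$, so $\mathbb Ee^{y_i}\le CZ_h(b+2he_i)/Z_h(b)$. By (5), concavity and the first claim, $\log Z_h(b)-\log Z_h(b-\delta e_i/2)\lesssim D$. So the slope of $\log Z_h$ in $b_i$ is $O^*(D)$, and the ratio is $e^{O^*(hD)}=O(1)$. ∎

### 6.2 Annealing by billiards

The measure $\nu_h$ is the $x$-marginal of the standard Gaussian on $\{(x,w):a_i\cdot x-b_i\le hw_i\text{ for all }i\}$. A *billiard step* on this polyhedron draws a fresh Gaussian velocity. It then follows $\ddot z=-z$, with elastic reflections, for an $\operatorname{Exp}(1)$ time.

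**Lemma 6.** *The billiard step is reversible and positive semidefinite, with spectral gap at least $1/3$. At stationarity its expected cost is $O^*(m^2)$.*

*Proof.* First consider Hamiltonian flow for a smooth $1$-strongly convex potential. Let $\mathcal A$ be its skew-adjoint generator, $\mathcal S=-\mathcal A^2$, and $\mathcal L$ the Langevin generator. On functions of position, the step is the compression of $(1+\mathcal S)^{-1}$. Its Dirichlet form is $\langle f,\mathcal S(1+\mathcal S)^{-1}f\rangle$.

For a test function $g$ of position, averaging over the velocity gives $\langle f,\mathcal Sg\rangle=-\langle f,\mathcal Lg\rangle$. Bochner's formula gives
$$\langle g,\mathcal S(1+\mathcal S)g\rangle=\mathbb E|\nabla g|^2+2\mathbb E|\nabla^2g|^2+\mathbb E(\mathcal Lg)^2\le3\,\mathbb E(\mathcal Lg)^2 .$$
The functions $\mathcal Lg$ are dense among those of mean zero. Cauchy–Schwarz therefore gives gap $1/3$.

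Now add to $|z|^2/2$ a growing multiple of the fourth powers of the violations. Almost every billiard trajectory has finitely many collisions in bounded time, each transversal to a single facet. So the smooth flows converge to it, and the inequality passes to the limit.

The stationary collision rate of wall $i$ is $O(\partial_{b_i}\log Z_h)=O(\mathbb Ev'(y_i)/h)$. Since $v'\le L^Cv+e^{-L}$, Lemma 5 bounds the total rate by $O^*(D/h)=O^*(m)$. Between collisions each slack is a constant plus a sinusoid. With $AA^\top$ precomputed, finding the next collision and updating all slacks and their derivatives costs $O(m)$. Drawing a fresh velocity costs $O(m^2)$. ∎

In phase $j$ we draw $w$ given the current $x$, take $L$ billiard steps, and keep the resulting $x_j$.

**Lemma 7.** *With probability $1-o(1)$, Step 2 costs $O^*(m^{7/3})$, and the sum in Step 4 equals $\log(Z_0/Z_{h_+})\pm o(\epsilon)$.*

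*Proof.* Let $g_j=V_{h_{j+1}}-V_{h_j}=\sum_i\psi(y_i)$, where $\psi(y)=v(yh_j/h_{j+1})-v(y)$. The function $v$ has a Gaussian left tail and grows quadratically on the right. So
$$\frac{|\psi|}\theta+\frac{\psi'^2}{\theta^2v''}\le L^Cv+e^{-L}.$$
By the third part of Lemma 5, $|g_j|\le1$ under $\nu_{h_j}$, apart from an event whose contribution to $\mathbb Ee^{|g_j|}$ is negligible. Brascamp–Lieb gives
$$\operatorname{Var}g_j\le\mathbb E\sum_i\frac{\psi'(y_i)^2}{v''(y_i)}\lesssim\theta^2m^{1/3}.$$
Consequently $\log(Z_{h_{j+1}}/Z_{h_j})=\log\mathbb Ee^{-g_j}=-\mathbb Eg_j\pm O^*(\theta^2m^{1/3})$. Summed over $j$, both the biases and the variances are $O^*(\Xi^{-C_0})$.

By Lemma 5, we may treat the given sample as drawn from $\nu_{h_-}$, and replace $Z_{h_-}$ by $Z_0$. Each $\nu_{h_j}$ is $O(1)$-warm for the next measure, up to negligible mass. By Lemma 6, every $x_j$ then has the right law up to negligible error.

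The same holds for later samples after conditioning on any event for $x_j$ of inverse polynomial probability. So the covariances between the terms, truncated to $[-1,1]$, are negligible. Chebyshev's inequality gives the accuracy. There are $O^*(m^{1/3})$ steps, and Markov's inequality gives the cost. ∎

### 6.3 Bounds on the multipliers

From now on $h=h_+$. The integral in (2) has the form $\sum_if_i(\Theta^\top a_i)$, with each $f_i$ convex on $\mathbb R^N$. The dual problem is to maximize
$$\mathcal D(\lambda)=\langle X,A^\top\lambda\rangle-\tfrac12|A^\top\lambda|^2-\sum_if_i^*(\lambda_i).$$
Let $\lambda^0$ and $\lambda^h$ be maximizers for hard and soft walls. Each row $\lambda_i$ is the integral of $\mathbf k$ against a nonnegative measure, whose mass $\Lambda_i$ we call the *force* on wall $i$. Thus $\Lambda_i/\ell\le|\lambda_i|\le2\Lambda_i$. The vector $-\Lambda$ is a subgradient of the optimal value, which is convex in $b$.

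**Lemma 8.** *Except with negligible probability, the following hold.*

1. *$a_i\cdot\Theta^h\mathbf k(z)\le b_i+hL$ for all $i$ and $z$.*
2. *All nonconstant coordinates of each $(\Theta^h)^\top a_i$ have size at most $L$.*
3. *$|\lambda_i^0|\lesssim1$ for all $i$, and $|\Theta^h-\Theta^0|^2\lesssim D$.*
4. *$\sum_{i\in S}|\lambda_i^h|\lesssim|S|+D$ for all $S\subseteq[m]$.*

*Proof.* At a fixed $z$, the first claim holds with $L/2$ in place of $L$, by Proposition 2 and the last part of Lemma 5. The field is $\operatorname{poly}(m)$-Lipschitz, so a union bound over a grid suffices. The coordinates in the second claim are $1$-Lipschitz in $X$, and have mean zero by stationarity.

Let $\Delta_S=F^0(b-\delta\mathbf 1_S)-F^0(b)$. Proposition 2 and Lemma 5 give $\mathbb E\Delta_S\lesssim|S|$. The gradient of $\Delta_S$ is the difference of the two minimizers, so strong convexity gives $|\nabla\Delta_S|^2\le2\Delta_S$. Thus $\sqrt{\Delta_S}$ is $1$-Lipschitz. Concentration and a union bound yield
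$$\Delta_S\lesssim|S|\quad\text{for all }S. \tag{6}$$
Singletons give the bound on $\lambda^0_i$.

Put $b^\pm=b\pm hL\mathbf 1$. By convexity and (6) with $S=[m]$, both $F^0(b^\pm)$ are within $O^*(D)$ of $F^0(b)$. For every $b'$ we have $F^h(b')\le F^0(b'-hL\mathbf 1)+1$. By the first claim, $\Theta^h$ is feasible for $b^+$. So $\Theta^h$ and $\Theta^0$ are both feasible and $O^*(D)$-optimal for the hard problem at $b^+$. Strong convexity bounds their distance.

Finally,
$$\tfrac\delta2\sum_{i\in S}\Lambda_i^h\le F^h(b-\tfrac\delta2\mathbf 1_S)-F^h(b)\le F^0(b^--\tfrac\delta2\mathbf 1_S)+1-F^0(b^+)\lesssim|S|+D.$$
The last step uses (6) and the fact that $b^--\frac\delta2\mathbf 1_S$ is the midpoint of $b-\delta\mathbf 1_S$ and $b-2hL\mathbf 1$. ∎

### 6.4 Solving many instances at once

An *epoch* is $m$ steps of the method in Fact 6.

**Lemma 9.** *For $m^{1/3}\le n\le m$, one epoch on $n$ instances costs $m^{\tau-1/2+o(1)}\sqrt n$ operations and $nm$ proximal calls.*

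*Proof.* Use the same random indices for all instances. Multiply the stored arrays by $AA^\top$ at the start. Then process the steps recursively:

1. Run the first half of the steps.
2. Multiply their increments by the submatrix of $AA^\top$ joining the two halves, and add the result to the pending gradients of the second half.
3. Run the second half.

At scale $s$ there are $m/s$ products of shape $s\times s$ by $s\times O(nN)$. For $s\ge n$, Fact 5 bounds their total as claimed. For $s<n$, splitting into square products gives $(m/s)(n/s)s^{\tau}m^{o(1)}\le m^{1+o(1)}n^{\tau-1}$, which is no larger. ∎

**Lemma 10.** *On the event of Lemma 8, $O^*(m^{1/3})$ epochs compute $F^h(X)$ with expected absolute error $O^*(\Xi^{-C_0})$. Each proximal call costs $O^*(m^{2/3})$.*

*Proof.* **Quadrature.** Replace the integral over $\mathbb T$ by the trapezoidal rule with $\lceil m^ah^{-1/2}\rceil$ points per side. Evaluating one $f_i$ now costs $O^*(m^{2/3})$, and so does a proximal call (Appendix A).

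At $\Theta^h$, each function $y_i(z)$ is at most $L$. Its derivatives of any fixed positive order are at most $\operatorname{polylog}(m)/h$. Since $L-y_i\ge0$, we also have
$$|\nabla y_i|^2\le2(L-y_i)\sup\|\nabla^2y_i\|.$$
The derivatives of $v$ have Gaussian left tails. So for fixed $j$, the $j$-th derivatives of $v(y_i)$ and $v'(y_i)\mathbf k$ are at most $h^{-j/2}\operatorname{polylog}m$.

The rule therefore has negligible error for the objective, its gradient and the multipliers at $\Theta^h$. By strong convexity, the discretized value $\hat F$, minimizer $\hat\Theta$ and multipliers $\hat\lambda$ are negligibly close to the true ones. From here on, $f_i$ and $\mathcal D$ refer to the discretized problem.

**Quadratic growth.** Choose $\Lambda_*=\Xi^{O(1)}$ so that $\sum_{i\in S}|\hat\lambda_i|\le\Lambda_*(|S|+D)$ for all $S$. Define the penalty $\mathsf p(\lambda_i)=h(|\lambda_i|-\Lambda_*)_+^2$. Taking $S=\{i:|\hat\lambda_i|>\Lambda_*\}$ gives
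$$\sum_i\mathsf p(\hat\lambda_i)\le h\Lambda_*^2D^2=:\eta .$$
We minimize $\mathcal E(\lambda)=\hat F-\mathcal D(\lambda)+\sum_i\mathsf p(\lambda_i)$, whose minimum is at most $\eta$.

Put $\hat u_i=\hat\Theta^\top a_i$ and $\beta_i=f_i^*(\lambda_i)-f_i^*(\hat\lambda_i)-\hat u_i\cdot(\lambda_i-\hat\lambda_i)\ge0$. Then $\hat F-\mathcal D(\lambda)\ge\sum_i\beta_i$. We claim that
$$h|\lambda_i-\hat\lambda_i|^2\lesssim\beta_i+\mathsf p(\lambda_i)+\mathsf p(\hat\lambda_i). \tag{7}$$
If either vector has norm above $2\Lambda_*$, the penalties suffice.

Otherwise the force on wall $i$ is $O^*(1)$. For $|t|\le1/L$ we have $v''(y+t)\le CLv'(y)+e^{-L}$. Hence $\nabla^2f_i\preceq O^*(1/h)I$ within distance $h/2L$ of $\hat u_i$. For every $e$ with $|e|\le h/2L$,
$$\beta_i\ge e\cdot(\lambda_i-\hat\lambda_i)-O^*(1/h)|e|^2 .$$
Taking $e=h\,\Xi^{-C}(\lambda_i-\hat\lambda_i)$ proves (7).

**Restarts.** Summing (7) gives $h|\lambda-\hat\lambda|^2\lesssim\mathcal E(\lambda)+\eta$. This also applies to a minimizer of $\mathcal E$. By Fact 6, $O^*(h^{-1/2})$ epochs take $\mathcal E$ to at most $\eta+\frac12(\mathcal E+\eta)$ in expectation. After $L$ restarts, $\mathbb E\,\mathcal E\le4\eta$. Return $\mathcal D(\lambda)$, which satisfies $0\le\hat F-\mathcal D(\lambda)\le\mathcal E(\lambda)$. ∎

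### 6.5 Putting it all together: proof of Theorem 3

With hard walls, define $F_\mu(X)=\max_\lambda\mathcal D(\lambda)-\frac\mu2|\lambda|^2$, with maximizer $\lambda_\mu$. Its gradient is $A^\top\lambda_\mu$, and
$$|\nabla F_\mu-\nabla F^0|^2\le2\big(\mathcal D(\lambda^0)-\mathcal D(\lambda_\mu)\big)\le\mu|\lambda^0|^2 .$$
Comparing with the constant field $\bar x$ gives $\mathbb E|\nabla F^0|^2\lesssim m$. Outside the event of Lemma 8, all these quantities are bounded by $\operatorname{poly}(m,|X|)$. The Gaussian Poincaré inequality therefore gives
$$\operatorname{Var}F^0\lesssim m,\qquad\operatorname{Var}(F_\mu-F^0)\lesssim m\mu,\qquad\operatorname{Var}(F^h-F^0)\lesssim m^{1/3}.$$

Let $\mu$ run through $1,\frac12,\dots,\mu_*$, where $\mu_*$ is the last such value that is at least $m^{-2/3}$. Write
$$\mathbb EF^h=\mathbb EF_1+\sum_{\mu<1}\mathbb E(F_\mu-F_{2\mu})+\mathbb E(F^h-F_{\mu_*}).$$
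Estimate the term at level $\mu$ from $\lceil\Xi^{C_0}m\mu\rceil$ independent matrices $X$, using level $\mu_*$ for the last term. The resulting $\bar F$ has variance $O^*(\Xi^{-C_0})$.

The problem defining $F_\mu$ is $\mu$-strongly concave. Restarting Fact 6 solves it to negligible error in $O^*(\mu^{-1/2})$ epochs, with polylogarithmic proximal calls. By Lemma 9, level $\mu$ costs
$$O^*\big(\mu^{-1/2}\cdot m^{\tau-1/2}\sqrt{m\mu}\big)=O^*(m^\tau).$$

The last term has $O^*(m^{1/3})$ instances, each needing $O^*(m^{1/3})$ epochs by Lemma 10. Its matrix products again cost $O^*(m^\tau)$. Its proximal calls cost
$$O^*(m^{1/3}\cdot m^{1/3}\cdot m\cdot m^{2/3})=O^*(m^{7/3}),$$
and $7/3\le\tau$.

For $C_0$ large, Chebyshev's and Markov's inequalities give $\bar F=\mathbb EF^h\pm o(\epsilon)$ with probability $1-o(1)$. Proposition 2 turns this into an estimate of $\log Z_{h_+}$, and Lemma 7 turns that into an estimate of $\log\gamma(P)$. ∎

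## Appendix A. Inexact subroutines

Here $N$ and $\ell$ are polylogarithmic. Nonnegativity of a trigonometric polynomial on $\mathbb T$ is a real-algebraic question in four variables of degree $O(\ell^2)$. It is decided exactly in $\operatorname{poly}(\ell)$ operations [Ren92]. This gives a membership oracle for each hard wall.

In Section 6, restrict the arguments of $f_i$ and $f_i^*$ to balls of radius $\operatorname{poly}(m)$. When $|X|\le m$, which fails with negligible probability, this changes neither the optimal values nor the proof of (7). The conjugate $f_i^*$ is then Lipschitz. The ellipsoid method [GLS88] computes its values and proximal maps to accuracy $2^{-L}$, using $\operatorname{poly}(N,L)$ evaluations or membership tests.

Such an error changes the one-step inequality behind Fact 6 by at most $\operatorname{poly}(m)2^{-L}$. These errors add over the steps, so their total is negligible.

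## Appendix B. Deferred proof of Proposition 1

In this appendix, $B=\operatorname{poly}(m\varrho/\delta)$ and $\ell=\lceil C\log^2B\rceil$, with $C$ as large as needed. The notation $\tilde O$ hides powers of $\log B$.

### B.1 Solving the hard-wall program

Subtract from $\Theta$ and $X$ the constant field at the known center, and call the results $w$ and $\xi$. Normalize each slack to equal $1$ at that center. Program (2) becomes
$$\min\tfrac12|w-\xi|^2\quad\text{subject to}\quad u_i:=\mathbf 1-G_iw\in\mathcal C\quad(i\le m).$$
Here $\mathcal C\subset\mathbb R^N$ is the cone of nonnegative trigonometric polynomials, with the normalized $L^2$ inner product, and $\mathbf 1$ is the constant polynomial. Let $G$ stack the $G_i$.

The function $f(\lambda)=\log\int_{\mathcal C}e^{-\lambda\cdot u}du$ is an $N$-logarithmically homogeneous self-concordant barrier for the dual cone [Gül96, BE15]. Translation invariance gives $-\nabla f(N\mathbf 1)=\mathbf 1$. The quantities $-\nabla f$ and $\nabla^2f$ are the mean and covariance of a logconcave law in dimension $N$. Sampling [LV06b] estimates them to relative accuracy $\sigma$ in $\tilde O(\sigma^{-2})$ operations.

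For a dual point $\lambda$, put $w=\xi-G^\top\lambda$ and $g_i=u_i/\mu+\nabla f(\lambda_i)$. Let $\rho_i$ be the dual local norm of $g_i$. The central point $w_\mu(\xi)$ has all $g_i=0$. Differentiating this equation gives
$$Dw_\mu=\big(I+G^\top(\mu\nabla^2f(\lambda))^{-1}G\big)^{-1}, \tag{8}$$
where $\nabla^2f(\lambda)$ is block diagonal.

**Lemma 11.** *Suppose all $\rho_i\le\rho$, where $10^{-6}m^{-1/2}\le\rho\le10^{-4}$. In $\tilde O(m^{\tau+o(1)})$ operations one can reach a point with all $\rho_i\le\rho/2$.*

*Proof.* Let $\sigma=\rho/(C\log m)$. Maintain $\bar g_i$ within $\sigma$ of $g_i$ in the dual local norm, and $\bar H_i$ within a factor $1\pm\sigma$ of $\nabla^2f(\lambda_i)$. Let $\bar\rho_i=|\bar g_i|_{\bar H_i^{-1}}$, so that $|\bar\rho_i-\rho_i|\le2\sigma$. While some $\bar\rho_i\ge\rho/3$, set
$$p_i=e^{\bar\rho_i/100\sigma}\mathbf 1_{\bar\rho_i\ge\rho/4},\qquad t_i=-\sigma\frac{p_i}{|p|}\frac{\bar g_i}{\bar\rho_i},\qquad\Delta\lambda=(GG^\top/\mu+\bar H)^{-1}t .$$

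**Progress.** Both $\Delta\lambda$ and $\Delta u/\mu$ have local norm at most $2\sigma$. By self-concordance, the new residual is $g_i+t_i$ up to $O(\sigma)$ times the local norm of $\Delta\lambda_i$. Accounting also for the change of norm,
$$\rho_i^{\rm new}\le\rho_i-0.9\,\sigma p_i/|p|+e_i,\qquad|e|\le\sigma/100 .$$
So $\Psi=\sum_ie^{\rho_i/100\sigma}$ drops by at least $|p|/200\ge\Psi/(300\sqrt m)$. The indices with $p_i=0$ carry only an inverse polynomial fraction of $\Psi$. Thus all $\rho_i\le2\rho$ throughout, and there are $O(\sqrt m\log m)$ steps.

**Refreshing.** After a step whose number is divisible by $2^j$, refresh each block whose total movement in the last $2^j$ steps exceeds $\sigma/(C\log m)$. Any time interval is a union of $O(\log m)$ dyadic ones, so the estimates remain valid. The bound on the step norms shows that $\tilde O(4^j)$ blocks are refreshed. There are $\tilde O(m)$ refreshes in total, each costing $\tilde O(m)$.

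**Linear algebra.** Apart from the scalar $|p|$, the linear system changes only in refreshed blocks. Choose $j_0$ with $4^{j_0}\approx m^{1/3}$. Every $2^{j_0}$ steps, update the inverse by the Woodbury formula and recompute its product with the right side. By Fact 5, level $j\ge j_0$ costs $\tilde O(\sqrt m\,2^{-j}\cdot m^{\tau-1/2+o(1)}2^j)$ in total. Between updates the pending rank is $\tilde O(m^{1/3})$, so a step costs $\tilde O(m^{4/3})$. ∎

Changing $\mu$ by a factor $1\pm10^{-5}/\sqrt N$ changes each $\rho_i$ by at most $2\cdot10^{-5}$. So $\tilde O(1)$ applications of Lemma 11 move $\mu$ by a factor $2^{\tilde O(1)}$. We proceed as follows.

1. Start at $\mu=1$ and $\lambda_i=N\mathbf 1$. This point is central for the input $\xi_0=G^\top\lambda$.
2. Raise $\mu$ to $2^{\tilde O(1)}$.
3. Replace $\xi_0$ by $\xi$, and add $G(G^\top G)^{-1}(\xi-\xi_0)$ to $\lambda$. This leaves $w$ unchanged.
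4. Lower $\mu$ to $e^{-\ell}$, then apply Lemma 11 until $\sum_i\rho_i^2\le10^{-8}$.

By Fact 2, near-central points have $u_i\in\mathcal C$. So $w$ is feasible and $u$ stays bounded. Since $\|\nabla^2f(\lambda_i)\|\le\operatorname{poly}(N)|u_i|^2/\mu^2$, the change in Step 3 is tiny in local norm.

At the end, the duality gap is at most $2\mu mN$. Both $w$ and $w_\mu$ are thus within $2\sqrt{\mu mN}$ of the optimum. Also $\lambda$ is within local distance $10^{-3}$ of the central point, so $\bar H$ gives the matrix (8) within a factor $2$.

### B.2 Sampling and rounding

**Sampling.** Shrink $K$ to diameter $\delta/10$ about the origin. Then $\gamma|_K$ is within $\delta/2$ of uniform. Solve (2) and output $\varphi(0)$ plus Gaussian noise of scale $e^{-c\sqrt\ell/2}$. The noise converts the $W_2$ bound of Proposition 2 into total variation. It changes $\gamma|_K$ by only $\operatorname{poly}(B)e^{-c\sqrt\ell/2}$.

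**Estimating the covariance.** Suppose the covariance $\Sigma$ of $K$ satisfies $\Sigma\preceq I$. Take $s^2=1/(C\log m)$, and draw $K_s$ as in Theorem 2.

For a measure with Poincaré constant $c$, the proximal sampler with step $\eta$ has norm at most $(1+\eta/c)^{-1}$ on mean-zero functions [CCSW22]. With $\eta=s^{-2}$, Fact 1 and the law of total variance give
$$\tfrac12s^2\Sigma\preceq\mathbb E\operatorname{Cov}(\gamma|_{K_s})\preceq s^2\Sigma .$$

The covariance of $\gamma|_{K_s}$ is the derivative at $y=0$ of the mean of $N(y,I)|_{K_s}$. Add the constant field $y$ to $X$. By Proposition 2, for $|y|\le1$ this mean is within $e^{-c\sqrt\ell}$ of the expected torus average of the central field. Both maps of $y$ have second derivatives at most $\operatorname{poly}(B)$, the latter being a Gaussian convolution of a Lipschitz map. So their derivatives are close as well.

It follows that the $d\times d$ block of (8) on the constant mode has expectation $\operatorname{Cov}(\gamma|_{K_s})$, up to $e^{-c\sqrt\ell}$. This block lies between $0$ and $I$, and we compute it within a factor $2$. Average $\tilde O(1)$ independent runs and divide by $s^2$. The matrix Hoeffding inequality gives $\tilde\Sigma$ with
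$$\tfrac14\Sigma-10^{-3}I\preceq\tilde\Sigma\preceq2\Sigma+10^{-3}I .$$

**Rounding.** The matrix $S=4(\tilde\Sigma+10^{-3}I)$ satisfies $\Sigma\preceq S\preceq8\Sigma+I/100$. Apply the inverse of its Cholesky factor to $K$. The covariance remains at most $I$, and its least eigenvalue $\lambda$ becomes at least
$$\frac{\lambda}{8\lambda+1/100}\ge\min(2\lambda,\tfrac1{20}).$$
Start with the outer ball scaled to radius $1$, so that $\lambda\ge1/\operatorname{poly}(d\varrho)$. Then $O(\log(d\varrho))$ rounds suffice. Each round changes the known aspect ratio by a constant factor, so it stays $\operatorname{poly}(d\varrho)$. ∎
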